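\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[margin=1.25in]{geometry}

\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\frako}{\mathfrak o}
\newcommand{\frakl}{\mathfrak l}
\newcommand{\frakp}{\mathfrak p}
\newcommand{\frakq}{\mathfrak q}
\newcommand{\frakr}{\mathfrak r}
\newcommand{\frakM}{\mathfrak M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calK}{\mathcal K}
\newcommand{\calM}{\mathcal M}
\newcommand{\calW}{\mathcal W}
\newcommand{\calX}{\mathcal X}
\newcommand{\bW}{\mathbf W}
\newcommand{\bs}{\backslash}
\DeclareMathOperator*{\Av}{\mathbb E}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

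\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The toric basis problem for division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The CM divisors of a definite quaternion algebra need not span its modular forms, and the defect is governed by central $L$-values. We show that this defect disappears for division algebras of sufficiently large degree $n$ over any number field.

We prove: (i) a local--global principle for the period of an automorphic representation over a fixed maximal subfield, against a fixed character; (ii) a mean square formula for these periods; and (iii) that the cycles attached to a single field span the cusp forms for a special order. In (i) the field may be any maximal subfield if $n$ is prime, and any one with Galois group $S_n$ in general. The proof rests on a joint equidistribution estimate for Hecke neighbors, with an error smaller than the mass of one point of a toric packet.
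\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field with adele ring $\A$, let $D$ be a central division algebra of degree $n$ over $F$, and let $E\subset D$ be a maximal subfield. Write $G=D^\times/F^\times$ and $T=E^\times/F^\times$, regarded as algebraic groups. The quotients
\[ X=G(F)\bs G(\A),\qquad [T]=T(F)\bs T(\A) \]
are compact, and we give each of them volume $1$.

\subsection{CM divisors: the classical picture}

Suppose first that $D$ is the definite quaternion algebra over $\Q$ of prime discriminant $p$. Eichler proved that the theta series formed from the entries of the Brandt matrices span $M_2(p)$; see \cite{Eic}. His solution of the basis problem was extended to special orders by Hijikata, Pizer and Shemanske \cite{HPS}, and to totally real fields by Martin \cite{Mar}.

The diagonal entries of Brandt matrices lead to a second basis problem. They are sums of optimal embedding numbers of imaginary quadratic orders. Each quadratic order thereby defines a divisor on the set of ideal classes, and one may ask whether these CM divisors span all functions on that set. We call this the \emph{toric basis problem}. In general they do not. By work of Waldspurger \cite{Wal}, Gross \cite{Gro} and B\"ocherer--Schulze-Pillot \cite{BSP}, a cuspidal eigenform is orthogonal to every CM divisor exactly when its central $L$-value is zero.

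The same zeros obstruct Hecke's original conjecture that one row of theta series is a basis. For $p\equiv3\pmod 4$ the CM divisor of $\mathbb Z[i]$ is supported on one class, and the row of that class misses every newform with vanishing central value.

\subsection{Connection with toric periods}

Now let $n$ be arbitrary. For a character $\chi$ of $[T]$ and an automorphic form $\phi$ on $X$, put
\[ P_\chi(\phi)=\int_{[T]}\phi(t)\overline{\chi(t)}\,dt. \]
The CM divisors are replaced by the \emph{packets} $[T]g$, $g\in G(\A)$. The toric basis problem then amounts to asking on which automorphic representations $\pi$ the period $P_1$ is nonzero.

For $n=2$ there are two conditions for $P_\chi$ to be nonzero on $\pi$. The first is local: $\chi_v$ must occur in $\pi_v|_{T_v}$ whenever $E_v$ is a field. This restriction problem was solved by Tunnell \cite{Tun} and Saito \cite{Sai}, and it underlies the local newform theory of \cite{Mar}. The second is global: by \cite{Wal}, one needs $L(1/2,\pi_E\otimes\chi^{-1})\ne0$. Both are tied to multiplicity one for $(G_v,T_v)$, which Martin singles out as the property likely to matter in other settings.

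For $n\ge3$ multiplicity one fails, and no formula for $P_\chi$ in terms of $L$-values is known. This leaves three questions. (1) For which $\pi$ is $P_\chi$ nonzero? (2) What takes the place of Waldspurger's formula? (3) Do the packets span?

The nearest earlier work known to us concerns periods that are controlled by $L$-functions. Zagier \cite{Zag} introduced automorphic forms with vanishing toric periods, and Cornelissen and Lorscheid \cite{CL} studied them for $\GL(2)$. Suzuki and Wakatsuki \cite{SW} prove nonvanishing for quaternion algebras as $E$ varies. Anandavardhanan and Prasad \cite{AP} study local--global questions for toric periods on $\mathrm{SL}(2)$, and \cite{BFG} treats Weil representations of unitary groups. In higher degree, packets have mostly been studied for their equidistribution, as in \cite{ELMV}, which bounds periods from above. A division algebra has no Fourier expansion from which to start a lower bound, and we know of no general nonvanishing theorem for it when $n\ge3$ and $(E,\chi)$ is prescribed.

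\subsection{Summary of results}

We answer all three questions when $n$ is large, assuming
\begin{equation}\label{H}\tag{H}
\text{$E/F$ has no intermediate fields, and some prime of $F$ is inert in $E$.}
\end{equation}
Equivalently, the Galois group of the normal closure is primitive and contains an $n$-cycle. This holds if the group is $S_n$. It holds for \emph{every} $E$ if $n$ is prime.

\subsubsection{Local results}
In Section \ref{sec:local} we consider the Hermitian forms
\[ \alpha_v(w,w')=\int_{T_v}\langle\pi_v(t)w,w'\rangle\overline{\chi_v(t)}\,dt. \]
If $E_v$ is a field, then $\alpha_v\ne0$ exactly when $\chi_v$ occurs in $\pi_v$. If it is not, we show that $\alpha_v\neq0$ for every infinite-dimensional $\pi_v$. So the local conditions have the same shape as for quaternion algebras.

\subsubsection{Global results}
Our main theorem says that there is no global condition.

\begin{thm}\label{thm:main}
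There is an absolute constant $n_0$ with the following property. Suppose $n\ge n_0$ and $E$ satisfies \eqref{H}. Let $\pi$ be an irreducible automorphic representation of $G(\A)$ with $\dim\pi>1$, and let $\chi$ be a character of $[T]$. Then $P_\chi$ is nonzero on $\pi$ if and only if $\chi_v$ occurs in $\pi_v|_{T_v}$ at every place $v$ where $E_v$ is a field.
\end{thm}

The local condition is automatic where $D$, $\pi$ and $\chi$ are all unramified. We deduce the theorem from a mean square formula. In Section \ref{sec:setup} we attach to a large real number $Z$ three inert primes $\frakp,\frakq,\frakr$ and a Hecke double coset supported at those primes, with coset representatives $g_\bW$. Let $N_Z$ be the order of $(\frako_E/\frakp\frakq\frakr)^\times/(\frako_F/\frakp\frakq\frakr)^\times$.

\begin{thm}\label{thm:mean}
In the setting of Theorem \ref{thm:main}, suppose $E/F$ is not cyclic. Then for every automorphic form $\phi\in\pi$,
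\[ \lim_{Z\to\infty}N_Z\Av_{\bW}\big|P_\chi(\pi(g_\bW)\phi)\big|^2
=\int_{T(\A)}\langle\pi(t)\phi,\phi\rangle\overline{\chi(t)}\,dt, \]
and the integral converges absolutely.
\end{thm}

Here $\Av$ denotes the average over a finite set. For factorizable $\phi$ the right side is $\prod_v\alpha_v(\phi_v,\phi_v)$. Theorem \ref{thm:mean2} covers cyclic fields as well.

Call an order $\calO\subset D$ \emph{adapted to $E$} if, at each $v$ where $E_v$ is a field, either $\calO_v\simeq M_n(\frako_v)$, or $E_v/F_v$ is unramified and $\frako_{E_v}$ embeds in $\calO_v$. For $n=2$ and $D_v$ division, the latter is the condition defining the special orders of unramified type in \cite{Mar}. Let $S(\calO)$ be the space of automorphic forms on $X/\hat\calO^\times$ orthogonal to the one-dimensional representations.

\begin{cor}\label{cor:basis}
Suppose $n\ge n_0$, $E$ satisfies \eqref{H}, and $\calO$ is adapted to $E$. A form in $S(\calO)$ whose integral over every packet $[T]g$ vanishes is zero. Thus the packets of the one field $E$ span the dual of every finite-dimensional subspace of $S(\calO)$.
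\end{cor}

We expect Theorem \ref{thm:main} to hold for much smaller $n$, perhaps for all $n\ge3$, but we cannot prove this. Our argument permits $n_0=10^{14}$. We have not tried to lower this value, since the method would not reach small degrees in any case.

\subsubsection{The method}
Opening the square in Theorem \ref{thm:mean} gives, for each $t\in[T]$, the correlation of $\phi$ along the Hecke neighbors of two points $x$ and $xt$. The main term comes from a set of $t$ of measure about $1/N_Z$, so the other correlations must be $o(1/N_Z)$. In degree $2$ such correlations appear in the work of Vatsal \cite{Vat} and Cornut \cite{Cor}, who use Ratner's theorems, and in the mixing conjecture of \cite{MV}. We need a strong rate. What makes one possible is that a prime of norm $p$ contributes about $p^{n-1}$ to $N_Z$, whereas a Hecke operator can save $p^{cn^2}$.

The three primes have separate roles. Equidistribution at $\frakr$ shows that only a very small set of relative positions modulo $\frakq$ can give a large correlation (Proposition \ref{prop:few}). Passing to a random neighbor at $\frakp$ moves the relative position off that set, unless $t$ belongs to the main term (Proposition \ref{prop:closing}). The second step is a closing lemma in the spirit of \cite{EMV} and \cite{LMW}. The first combines Hecke equidistribution \cite{COU} with a use of Cauchy--Schwarz like that in \cite{Ven}. For $n=2$, toric integrals of matrix coefficients occur in the variance formula of Luo, Rudnick and Sarnak \cite{LRS}, together with a central $L$-value.

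\section{Local preliminaries}

In this section and the next, $F$ is a local field of characteristic $0$ and $n\ge200$. If $F$ is nonarchimedean, it has integers $\frako$, uniformizer $\varpi$ and residue field $\F_q$, and we put $K=\PGL_n(\frako)$. In Sections \ref{sec:sph} and \ref{sec:nbrs}, $F$ is nonarchimedean and implied constants depend only on $n$.

\subsection{Spherical functions}\label{sec:sph}

For integers $\mu_1\ge\dots\ge\mu_n=0$, put $c_k=\mu_k-\mu_{k+1}$, $k^*=\min(k,n-k)$ and
\[ \|\mu\|=\sum_{k=1}^{n-1}c_kk^*,\qquad d(\mu)=\prod_{k=1}^{n-1}q^{c_kk(n-k)}. \]
By \cite[V.2]{Mac}, the ratio $|K\varpi^\mu K/K|/d(\mu)$ lies between $1$ and $2^{n-1}$. Since $d(\mu)\ge2^{n-1}$ for $\mu\ne0$, we have
\begin{equation}\label{eq:deg}
d(\mu)\le|K\varpi^\mu K/K|\le d(\mu)^2.
\end{equation}

Call an irreducible unramified unitary representation of $\PGL_n(F)$ \emph{large} if, for some factorization $n=ab$ with $a\ge2$, its Satake parameters are
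\[ y_iq^{(b+1)/2-j}\quad(1\le i\le a,\ 1\le j\le b),\qquad q^{-1/2}\le|y_i|\le q^{1/2}. \]

\begin{lemma}\label{lem:sph}
The spherical function of a large representation satisfies
\[ |\varphi(\varpi^\mu)|\le(nq^{-n/10})^{\|\mu\|}. \]
\end{lemma}

\begin{proof}
Let $z=(z_1,\dots,z_n)$ be the Satake parameters. Among the exponents $(b+1)/2-j$, each repeated $a$ times, the $i$-th largest is at most $(b+1)/2-i/a$. So the $k$ largest have sum at most $k(n-k)/2a+k/2$. The inverses $z_i^{-1}$ have the same form, and $\prod|z_i|=1$. Hence any product of $k$ of the $z_i$ has absolute value at most $q^{k(n-k)/4+k^*}$.

The eigenvalue of $K\varpi^\mu K$ is $d(\mu)^{1/2}P_\mu(z;q^{-1})$, where $P_\mu$ is the Hall--Littlewood polynomial \cite[V.3]{Mac}. This polynomial is a sum of monomials indexed by semistandard tableaux of shape $\mu$, with coefficients in $[0,1]$ \cite[III.5]{Mac}. Such a tableau has $c_k$ columns of length $k$, each with at most $\binom nk\le n^{k^*}$ fillings. Dividing by $|K\varpi^\mu K/K|$ gives
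\[ |\varphi(\varpi^\mu)|\le\prod_k\big(n^{k^*}q^{-k(n-k)/4+k^*}\big)^{c_k}. \]
Finally, $k(n-k)/4-k^*\ge k^*(n/8-1)\ge k^*n/10$.
\end{proof}

\subsection{Subspaces and neighbors}\label{sec:nbrs}

Let $\Gr_k$ be the set of $k$-dimensional subspaces of $\F_q^n$, where $k\le n/2$. Then $|\Gr_k|\asymp q^{k(n-k)}$. For $W\in\Gr_k$, let $L_W\subset\frako^n$ be its preimage, and choose $g_W$ with $g_W\frako^n=L_W$. We have $hg_WK=g_{hW}K$ for $h\in K$. Put
\[ j(W,W')=\dim(W+W')-k. \]
If $j=j(W,W')$, then $g_W^{-1}g_{W'}$ has $j$ elementary divisors $\varpi$, another $j$ equal to $\varpi^{-1}$, and the rest equal to $1$. Thus it has $\|\mu\|=2j$.

For $h\in\PGL_n(\F_q)$, or $h\in K$, let $\rk(h)$ be the least rank over $\F_q$ of $h-c$, $c\in\F_q$. At most $q^{2n\rho}$ elements of $\PGL_n(\F_q)$ have $\rk(h)<\rho$.

\begin{lemma}\label{lem:grass}
Suppose $\rk(h)\ge\rho\ge4k\ge12$. The proportion of $W\in\Gr_k$ with $j(W,hW)<k/2$ is $O(q^{-k\rho/10})$. Consequently, for a large representation,
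\[ \Av_{W\in\Gr_k}|\varphi(g_W^{-1}hg_W)|\ll q^{-k\rho/10}. \]
\end{lemma}

\begin{proof}
Choose $w_1,\dots,w_k\in\F_q^n$ independently and uniformly. With probability at least $1/4$ they are linearly independent, and then their span $W$ is uniform in $\Gr_k$. Say that step $i$ fails if $w_i$ and $hw_i$ are dependent modulo the span of all $w_l,hw_l$ with $l<i$. Every nontrivial linear combination of $1$ and $h$ has rank at least $\rho$. So, given the earlier steps, step $i$ fails with probability at most
\[ (q+1)q^{2k-\rho}\le2q^{-2\rho/5}. \]
If at most $k/4$ steps fail, then $\dim(W+hW)\ge3k/2$. This proves the first claim. The second follows from it and Lemma \ref{lem:sph}.
\end{proof}

Fix $k$. Say that a homothety class of lattices $[L']$ \emph{precedes} $[L]$ if there are representatives with $\varpi L'\subset L\subset L'$ and $\dim L/\varpi L'=k$. This relation is invariant under $\PGL_n(F)$, and $[\frako^n]$ precedes each $[L_W]$.

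\begin{lemma}\label{lem:pred}
If $j=j(W,W')$, the number of classes preceding both $[L_W]$ and $[L_{W'}]$ is $O(q^{-j(n-j)}|\Gr_k|)$.
\end{lemma}

\begin{proof}
As $L_W$ and $L_{W'}$ have the same volume, such a class has a representative $L'$ with
\[ L_W+L_{W'}\subset L'\subset\varpi^{-1}(L_W\cap L_{W'}). \]
It corresponds to a subspace of dimension $n-k-j$ in an $\F_q$-space of dimension $n-2j$. Now use $(n-k-j)(k-j)=k(n-k)-j(n-j)$.
\end{proof}

\subsection{The size of a torus element}

Let $F$ be arbitrary again. Let $D$ be a central simple $F$-algebra of degree $n$, and $E\subset D$ an \'etale subalgebra of degree $n$. Write $G=D^\times/F^\times$ and $T=E^\times/F^\times$. If $t\in T$ has eigenvalues $t_1,\dots,t_n$, set
\[ d(t)=\prod_{i\ne j}\max(1,|t_i/t_j|), \]
where $|\cdot|$ extends the normalized absolute value of $F$. Then $d(t^{-1})=d(t)$ and $d(tt')\le d(t)d(t')$.

\begin{lemma}\label{lem:vol}
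For a fixed compact neighborhood $\Omega$ of $1$ in $G$, we have
\[ \vol(\Omega\cap t\Omega t^{-1})\asymp d(t)^{-1}\qquad(t\in T). \]
\end{lemma}

\begin{proof}
Cover $\Omega$ by finitely many left translates of a small neighborhood $U$. Each $aU\cap tbUt^{-1}$ lies in a left translate of $U^{-1}U\cap tU^{-1}Ut^{-1}$, so the claim does not depend on $\Omega$. The chart $x\mapsto1+x$, on elements of trace zero, commutes with conjugation. It therefore suffices to treat a box in the Lie algebra. The $E$-bimodule $D/E$ is a direct sum of lines over finite extensions of $F$. On each line $t$ acts by a scalar, and the conjugates of these scalars are the $t_i/t_j$. For a box that is a product of balls the claim is then clear.
\end{proof}

\section{Local toric periods}\label{sec:local}

Keep $G$ and $T$ as just above. Let $\pi$ be an irreducible unitary representation of $G$, and $\chi$ a unitary character of $T$. For smooth vectors, put
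\[ \alpha(w,w')=\int_T\langle\pi(t)w,w'\rangle\overline{\chi(t)}\,dt. \]
If $E$ is a field, then $T$ is compact, and $\alpha\ne0$ exactly when $\chi$ occurs in $\pi|_T$.

If $\pi$ is infinite dimensional, the standard decay of matrix coefficients (\cite{Cow}, \cite{CHH}) gives
\begin{equation}\label{eq:decay}
|\langle\pi(t)w,w'\rangle|\le\nu(w)\nu(w')\,d(t)^{-\epsilon}
\end{equation}
for some $\epsilon>0$ and some continuous seminorm $\nu$ on the smooth vectors. So $\alpha$ converges absolutely and is continuous.

\begin{prop}\label{prop:local}
If $E$ is not a field and $\pi$ is infinite dimensional, then $\alpha\ne0$.
\end{prop}

\begin{proof}
Write $1=e_1+e_2$ with nonzero orthogonal idempotents of $E$. The group $U=1+e_1De_2$ is abelian, with dual $V=e_2De_1$. It is normalized by the centralizer $M\supset T$ of $e_1$ in $G$. For a bounded Borel function $\psi$ on $V$, let $Q(\psi)$ be the operator given by the spectral theorem for $\pi|_U$. For $g\in M$,
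\[ \pi(g)Q(\psi)\pi(g)^{-1}=Q(\psi\circ g^{-1}). \]

Over $\bar F$, the space $V$ is a rectangular block of matrix entries $\xi_{ij}$, and $t\in T$ multiplies $\xi_{ij}$ by $t_i/t_j$. Let $V'$ be the set where some $\xi_{ij}$ vanishes. We claim $Q(1_{V'})=0$. Since matrix coefficients tend to zero, there are no $U$-fixed vectors, so $Q(1_{\{0\}})=0$. For $\xi\ne0$, each $(g\xi)_{ij}$ is a nonzero regular function of $g\in M$, so $g\xi\notin V'$ for almost all $g$. By Fubini's theorem, any vector $w$ satisfies $Q(1_{V'})\pi(g)w=0$ for almost all $g\in M$. By continuity this holds for $g=1$, proving the claim.

Choose a smooth vector $w$ and a compact set $C\subset V\smallsetminus V'$ with $Q(1_C)w\ne0$. Let $C'\subset V\smallsetminus V'$ be a compact neighborhood of $C$. Fix $\psi\in C_c^\infty(V)$ with $0\le\psi\le1$ and $\psi=1$ near $0$. For small $z\in F^\times$ and $\zeta\in C'$, put
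\[ \psi_\zeta(\xi)=\psi((\xi-\zeta)/z),\qquad w_\zeta=Q(\psi_\zeta)w. \]
The vector $w_\zeta$ is smooth, being the convolution of $w$ with a Schwartz function on $U$. We have
\begin{equation}\label{eq:avg}
|z|^{-\dim V}\int_{C'}\alpha(w_\zeta,w_\zeta)\,d\zeta
=\int_T\big\langle Q(\Psi_t)\overline{\chi(t)}\pi(t)w,w\big\rangle\,dt,
\end{equation}
where
\[ \Psi_t(\xi)=|z|^{-\dim V}\int_{C'}\psi_\zeta(\xi)\psi_\zeta(t^{-1}\xi)\,d\zeta. \]

The functions $\Psi_t$ are nonnegative and uniformly bounded. The $\xi_{ij}$ are bounded away from $0$ near $C'$, so $\Psi_t=0$ unless every $t_i/t_j$ is $1+O(z)$. Such $t$ form a set of volume $O(|z|^{n-1})$, on which $\overline{\chi(t)}\pi(t)w\to w$ uniformly as $z\to0$. On a subset of volume $\gg|z|^{n-1}$ we have $\Psi_t\gg1_C$. So \eqref{eq:avg} is the sum of a positive term $\gg|z|^{n-1}$ and a term $o(|z|^{n-1})$. It is nonzero for small $z$.
\end{proof}

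\begin{lemma}\label{lem:unr}
Suppose $F$ is nonarchimedean, $D=M_n(F)$ and $\frako_E\subset M_n(\frako)$. Give $T\cap K$ volume $1$, and let $\pi$ be large.
\begin{enumerate}[(i)]
\item If $E/F$ is unramified, then $\int_{T\smallsetminus K}|\varphi(t)|\,dt\ll_nq^{-n/10}$.
\item If $E$ is a field and $\chi$ is trivial on $T\cap K$, then $\chi$ occurs in $\pi|_T$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the elementary divisors of $t$ are given by the valuations of its eigenvalues. So each $K\varpi^\mu K$ meets at most $n!$ cosets of $T\cap K$, and we may sum Lemma \ref{lem:sph} over $\mu\ne0$. In (ii), there are at most $n$ cosets, and $|\varphi|\le nq^{-n/10}<1/n$ on the nontrivial ones. Thus $\alpha$ is nonzero on the spherical vector.
\end{proof}

\section{Automorphic forms and Hecke operators}

\subsection{Global notation}

We return to the notation of the introduction, and assume $n\ge200$. Fix a maximal order $\calO_D\supset\frako_E$, and let $K_v\subset G_v$ be the image of $\calO_{D,v}^\times$. At a finite place where $D$ splits, identify $\calO_{D,v}$ with $M_n(\frako_v)$.

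Fix $\pi$ and $\chi$ as in Theorem \ref{thm:main}, and an automorphic form $\phi\in\pi$. In particular, $\phi$ is bounded and is finite under a maximal compact subgroup at infinity. Let $S$ be a finite set of places which contains the infinite ones and those where $D$, $E$ or $\chi$ ramifies, and such that $K^S=\prod_{v\notin S}K_v$ fixes $\phi$. Give $K_v$ and $T_v\cap K_v$ volume $1$ for $v\notin S$. By \cite[Theorem 1]{HC},
\begin{equation}\label{eq:repro}
\phi=\pi(f)\phi\quad\text{for some } f=f_S\otimes1_{K^S}\in C_c^\infty(G(\A)).
\end{equation}
Enlarging $S$, we choose a symmetric compact neighborhood $\Omega=\Omega_S\times K^S$ of $1$ which contains the support of $f$ and satisfies
\[ G(\A)=G(F)\Omega,\qquad T(\A)=T(F)(\Omega\cap T(\A)). \]
From now on, implied constants may depend on all of these data, but on nothing else.

For $t\in T(\A)$, put $d(t)=\prod_vd(t_v)$. We apply \eqref{eq:deg} outside $S$ and Lemma \ref{lem:vol} in $S$. For each fixed $i\ge1$, this gives
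\begin{equation}\label{eq:gvol}
d(t)^{-2}\ll\vol(\Omega\cap t\Omega t^{-1})\asymp\vol(\Omega^i\cap t\Omega^it^{-1})\ll d(t)^{-1}.
\end{equation}

Let $\calX$ be the group of one-dimensional automorphic representations of $G(\A)$. Through the reduced norm, these are the idele class characters of order dividing $n$. Those unramified outside $S$ form a finite subgroup $\calX_S$. For $v\notin S$, the norm from $\frako_{E_v}^\times$ to $\frako_v^\times$ is surjective. So a character trivial on $T_v\cap K_v$ for all $v\notin S$ lies in $\calX_S$. Let $L^2_0(X)$ be the orthogonal complement of $\calX$ in $L^2(X)$.

\subsection{Equidistribution of neighbors}

\begin{lemma}\label{lem:large}
Let $\sigma\subset L^2_0(X)$ be irreducible. Then $\sigma_v$ is infinite dimensional whenever $G_v$ is noncompact. It is large whenever $v$ is finite, $D_v$ is split and $\sigma_v$ is unramified.
\end{lemma}

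\begin{proof}
The first claim follows from strong approximation. By \cite{BR}, there is a discrete automorphic representation of $\GL_n(\A)$ that agrees with $\sigma$ at the split places. By \cite{MW}, it is the Speh representation formed from $b$ copies of a unitary cuspidal representation of $\GL_a(\A)$, where $n=ab$. The first claim rules out $a=1$. The bounds on the $y_i$ are those of \cite{JS}.
\end{proof}

For a prime $\frakl\notin S$ of norm $l$, and $k\le n/2$, define an operator on right $K_\frakl$-invariant functions by
\[ A_{\frakl,k}u(x)=\Av_{W\in\Gr_k(\F_l)}u(xg_W). \]
Since $L^2_0(X)$ is a Hilbert direct sum of irreducible representations, Lemmas \ref{lem:sph} and \ref{lem:large} give
\begin{equation}\label{eq:gap}
\|A_{\frakl,k}u\|_2\ll l^{-kn/10}\|u\|_2\qquad(u\in L^2_0(X)^{K_\frakl}).
\end{equation}
We need a pointwise form of this bound for products of two translates of $\phi$.

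\begin{lemma}\label{lem:equi}
Let $g_1,g_2\in G(\A)$ have trivial components at $\frakl$. Put
\[ u(x)=\phi(xg_1)\overline{\phi(xg_2)},\qquad B=\Omega\cap g_1\Omega g_1^{-1}\cap g_2\Omega g_2^{-1}. \]
Then, uniformly in $x\in X$,
\[ A_{\frakl,k}u(x)=\sum_{\omega\in\calX}\langle u,\omega\rangle A_{\frakl,k}\omega(x)+O\big(l^{-kn/10}\vol(B)^{-1/2}\big). \]
\end{lemma}

\begin{proof}
The sum is finite, since $u$ is fixed by a compact open subgroup of the finite adelic group. For any $b\in B$, \eqref{eq:repro} gives
\[ \phi(xg_i)=\int_{\Omega^2}f(g_i^{-1}bg_ic_i)\,\phi(xbg_ic_i)\,dc_i. \]
Multiply these formulas, conjugating the second, and average over $b$. With $R$ denoting right convolution, we get $u=\int R(\kappa_c)u_c\,dc$ over $c=(c_1,c_2)\in\Omega^2\times\Omega^2$, where
\[ u_c(x)=\phi(xg_1c_1)\overline{\phi(xg_2c_2)},\qquad|\kappa_c|\ll\vol(B)^{-1}1_B. \]
Each $u_c$ is $K_\frakl$-invariant and $O(1)$. The component of $\kappa_c$ at $\frakl$ is $1_{K_\frakl}$. Hence $R(\kappa_c)$ commutes with $A_{\frakl,k}$, as well as with the projection to $L^2_0(X)$. As $X$ is compact and $B\subset\Omega$, Cauchy--Schwarz shows that $R(\kappa_c)$ maps $L^2(X)$ to $C(X)$ with norm $O(\vol(B)^{-1/2})$. Now apply \eqref{eq:gap} to the projection of $u_c$.
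\end{proof}

\section{Correlations of Hecke neighbors}

We now assume \eqref{H}, and that $n$ exceeds a suitable absolute constant.

\subsection{Three primes}\label{sec:setup}

Let $Z$ be large. By the Chebotarev density theorem, there are primes $\frakp,\frakq,\frakr\notin S$, inert in $E$, whose norms $p,q,r$ satisfy
\[ Z\le p\le2Z,\qquad Z^{150}\le q\le2Z^{150},\qquad Z^{1/200}\le r\le2Z^{1/200}. \]
Any such choice will do. Put
\[ m=\lfloor n/4\rfloor,\qquad k=\lceil3\sqrt n\,\rceil,\qquad\eta=Z^{-152n},\qquad Y=Z^{mn/20}. \]
Then $4k\le n$ and $(pqr)^n\eta\to0$. We will also use the following inequalities:
\begin{align}
q^{-2k^2/5}+r^{-mn/10}q^{kn}&\ll\eta^2,\label{eq:p1}\\
r^{n^2}q^{8kn}\eta^{-2}Y^{-1}&\ll\eta,\label{eq:p2}\\
p^{-mn/10}Yq^{kn}r^{mn}&\ll\eta,\label{eq:p3}\\
p^{n+n^2/6-m(n-m)}&\ll Y^{-1}.\label{eq:p4}
\end{align}
To check them, note first that $q^{-2k^2/5}\le Z^{-540n}$. For the four remaining terms, the ratio of the left side to the right side is $Z^{-cn^2+O(n^{3/2})}$ up to a constant factor. Here the $O$-constant is absolute, and $c$ equals $1/8000$, $3/400$, $9/800$ and $1/120$ respectively. These inequalities determine $n_0$.

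Let $\bW=(W_\frakp,W_\frakq,W_\frakr)$ range over $\Gr_m(\F_p)\times\Gr_k(\F_q)\times\Gr_m(\F_r)$, and put $g_\bW=g_{W_\frakp}g_{W_\frakq}g_{W_\frakr}$. Since $\frakp$ is inert, $T_\frakp\subset K_\frakp$. Let $T_\frakp^1$ be the kernel of reduction $T_\frakp\to\PGL_n(\F_p)$, so that $T_\frakp/T_\frakp^1=\F_{p^n}^\times/\F_p^\times$. Every $t\in T_\frakp\smallsetminus T_\frakp^1$ has $\rk(t)=n$. The same applies to $\frakq$ and $\frakr$, and $N_Z$ is the product of the three indices.

The main term will come from the set
\[ \frakM=\{s\in T(\A):s_\frakp\in T_\frakp^1,\ d(s)\le Y\}. \]
The goal of this section is the following bound away from $\frakM$.

\begin{thm}\label{thm:minor}
If $t\in T(\A)\smallsetminus T(F)\frakM$, then for all $x\in T(\A)$,
\[ \Av_\bW\phi(xg_\bW)\overline{\phi(xtg_\bW)}\ll\eta. \]
\end{thm}

\subsection{Few relative positions correlate}

For $x\in X$, let $\lambda(x)$ be the function $(W_\frakq,W_\frakr)\mapsto\phi(xg_{W_\frakq}g_{W_\frakr})$. We view it as a vector in $L^2$ of the uniform probability measure, so $\|\lambda(x)\|\ll1$. Put
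\[ \calK(x,y)=\langle\lambda(x),\lambda(y)\rangle. \]
The map $\lambda$ is right invariant under $K_v$ for $v\notin S\cup\{\frakq,\frakr\}$, and under the kernels of reduction on $K_\frakq$ and $K_\frakr$. Moreover, $\calK(xh,yh)=\calK(x,y)$ for $h\in K_\frakq K_\frakr$.

\begin{lemma}\label{lem:orth}
If $h,h'\in K_\frakq$ and $\rk(h'^{-1}h)\ge4k$, then $\calK(yh,yh')\ll\eta^2$ for all $y\in X$.
\end{lemma}

\begin{proof}
We have $\calK(yh,yh')=\Av_WA_{\frakr,m}u_W(y)$, where $W$ runs over $\Gr_k(\F_q)$ and
\[ u_W(x)=\phi(xg_{hW})\overline{\phi(xg_{h'W})}. \]
The common stabilizer of $hW$ and $h'W$ in $K_\frakq$ has index $O(q^{2kn})$. So the error term in Lemma \ref{lem:equi} is $O(r^{-mn/10}q^{kn})$.

This stabilizer contains the diagonal units in a basis adapted to both subspaces. Hence $\langle u_W,\omega\rangle=0$ unless $\omega\in\calX_S$. For such $\omega$, the function $\omega\phi$ is $K_\frakq$-invariant, and so
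\[ |\langle u_W,\omega\rangle|=|\langle\pi(g_{h'W}^{-1}g_{hW})\phi,\omega\phi\rangle|\ll|\varphi_\frakq(g_W^{-1}h'^{-1}hg_W)|. \]
By Lemma \ref{lem:grass} with $\rho=4k$, the average of this over $W$ is $O(q^{-2k^2/5})$. Now use \eqref{eq:p1}.
\end{proof}

For $\xi,\xi'\in\Omega$, let $h(\xi,\xi')\in\PGL_n(\F_q)$ be the reduction of $\xi'_\frakq\xi_\frakq^{-1}$.

\begin{prop}\label{prop:few}
There is a set $H\subset\PGL_n(\F_q)$ with $|H|\le r^{n^2}q^{8kn}\eta^{-2}$ such that $\calK(\xi,\xi')\ll\eta$ whenever $\xi,\xi'\in\Omega$ and $h(\xi,\xi')\notin H$.
\end{prop}

\begin{proof}
For $a\in\PGL_n(\F_r)$ and $h\in\PGL_n(\F_q)$, put
\[ I(a,h)=\int_{\Omega_S^2}\int_{\Omega_S^2}|\calK(z,z'ah)|\,dz\,dz'. \]
Let $a$ be the reduction of $\xi'_\frakr\xi_\frakr^{-1}$, and let $h=h(\xi,\xi')$. The invariance properties of $\calK$ give $\calK(\xi,\xi')=\calK(\xi_S,\xi'_Sah)$. By \eqref{eq:repro}, this is $O(I(a,h))$.

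Now fix $a$, and let $J\subset\PGL_n(\F_q)$ have at least $q^{8kn}\eta^{-2}$ elements. For each $h'$, at most $q^{8kn}$ elements $h$ have $\rk(h'^{-1}h)<4k$. Choose $\epsilon_h$ of absolute value $1$ to match the phases of the $\calK(z,z'ah)$. Cauchy--Schwarz and Lemma \ref{lem:orth} give
\begin{align*}
\sum_{h\in J}|\calK(z,z'ah)|&=\Big\langle\lambda(z),\sum_{h\in J}\epsilon_h\lambda(z'ah)\Big\rangle
\ll\Big(\sum_{h,h'\in J}|\calK(z'ah,z'ah')|\Big)^{1/2}\\
&\ll\big(|J|^2\eta^2+|J|q^{8kn}\big)^{1/2}\ll|J|\eta.
\end{align*}
So the average of $I(a,\cdot)$ over any such $J$ is at most $C\eta$, for a fixed constant $C$. Therefore fewer than $q^{8kn}\eta^{-2}$ elements $h$ satisfy $I(a,h)>C\eta$. Let $H$ be the union of these exceptional sets over all $a$.
\end{proof}

\subsection{A closing lemma}

Let $x,y\in\Omega\cap T(\A)$ and $t=yx^{-1}$. For each $W\in\Gr_m(\F_p)$, choose decompositions
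\begin{equation}\label{eq:dec}
xg_W=\gamma_W\xi_W,\qquad yg_W=\gamma'_W\xi'_W\qquad(\gamma_W,\gamma'_W\in G(F),\ \ \xi_W,\xi'_W\in\Omega).
\end{equation}
Put $h_W=h(\xi_W,\xi'_W)$. This is the reduction modulo $\frakq$ of $\gamma_W'^{-1}t_\frakq\gamma_W$.

\begin{prop}\label{prop:closing}
If $t\notin T(F)\frakM$, then each fiber of $W\mapsto h_W$ has density $O(Y^{-1})$ in $\Gr_m(\F_p)$.
\end{prop}

\begin{proof}
A superscript $\frakp$ will mean that the component at $\frakp$ is replaced by $1$. Write $W^*=x_\frakp W$, and let $o$ be the class of the standard lattice at $\frakp$. By \eqref{eq:dec},
\begin{equation}\label{eq:vertex}
\gamma_Wo=[L_{W^*}],\qquad\gamma'_Wo=[L_{t_\frakp W^*}],\qquad\gamma_W^\frakp,\ (\gamma'_W)^\frakp\in\Omega^2.
\end{equation}
Let $\calW$ be a fiber, and $\mu$ its density. Fix $W_0\in\calW$, and write $\gamma_0,\gamma'_0$ for $\gamma_{W_0},\gamma'_{W_0}$. For $W\in\calW$, put
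\[ \delta_W=\gamma_W\gamma_0^{-1},\qquad\delta'_W=\gamma'_W\gamma_0'^{-1}. \]
The equality $h_W=h_{W_0}$ says that
\begin{equation}\label{eq:cong}
\delta'_W\equiv t_\frakq\delta_Wt_\frakq^{-1}\pmod\frakq.
\end{equation}
If $\calW$ is large, we will turn this congruence into an identity in $G(F)$.

\medskip\noindent
\emph{Step 1: a large fiber generates $D$ quickly.}
Fix $\theta\in\frako_E$ with $E=F(\theta)$. Let $\calM\subset D$ be the $E$-bimodule generated by the elements $e_W=\delta_W^{-1}\theta\delta_W$, $W\in\calW$. It contains $E$, since $e_{W_0}=\theta$.

The $e_W$ are bounded at $S$, integral outside $S\cup\{\frakp\}$, and lie in $\frakp^{-2}\calO_{D,\frakp}$. They fall into at most $p^{2\dim_F\calM}$ classes modulo $\calO_{D,\frakp}$. Two in the same class differ by an element of a fixed finite set. If $e_W=e_{W'}$, then $\gamma_{W'}\in T(F)\gamma_W$, so $W'\in T_\frakp W$ by \eqref{eq:vertex}. Hence
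\[ |\calW|\ll p^{n+2\dim_F\calM}. \]
If $\dim_F\calM\le n^2/12$, we are done by \eqref{eq:p4}. So assume $\dim_F\calM>n^2/12$.

We claim that $\calM^{24}=D$. Over $\bar F$, identify $D$ with the matrix algebra and $E$ with its diagonal. Then $\calM$ is spanned by the matrix units $(i,j)$ in a set that is stable under the Galois group $\Gamma\subset S_n$. Let $A$ be the set of $g\in\Gamma$ such that $(1,g(1))$ occurs in $\calM$. Then $|A|>|\Gamma|/12$, and $A$ properly contains the stabilizer of $1$. By \eqref{H}, $A$ generates $\Gamma$. A theorem of Olson \cite{Ols} states that a generating set $A\ni1$ of a finite group satisfies
\[ |A^i|\ge\min\big(|\Gamma|,(i+1)|A|/2\big). \]
So $A^{24}=\Gamma$. For $g\in A^i$, the unit $(1,g(1))$ occurs in $\calM^i$. The claim follows by Galois invariance.

\medskip\noindent
\emph{Step 2: lifting the congruence.}
Call $(z,z')\in D\times D$ a \emph{pair of depth $i$} if both entries are $O(1)$ at $S$, are integral outside $S\cup\{\frakp\}$, lie in $\frakp^{-i}\calO_{D,\frakp}$, and satisfy $z'\equiv t_\frakq zt_\frakq^{-1}\pmod\frakq$. Depths add under multiplication, and $(\theta,\theta)$ has depth $0$. By \eqref{eq:vertex} and \eqref{eq:cong}, applying $(\Ad\delta_W^{-1},\Ad\delta_W'^{-1})$ turns a pair of depth $i$ into one of depth $i+2$. We use these operations only a bounded number of times. By Step 1, there are pairs $(z_i,z'_i)$ of depth $48$ such that the $z_i$ form a basis of $D$.

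If $(z,z')$ has depth $144$, then the reduced traces of $z$ and $z'$ are equal. Indeed, their difference $c\in F$ satisfies
\[ \prod_v|c|_v\ll p^{144}q^{-1}\ll Z^{-6}, \]
so $c=0$ by the product formula.

In particular, $\tr(z_iz_j)=\tr(z'_iz'_j)$. As the trace form is nondegenerate, the linear map $\Lambda\colon z_i\mapsto z'_i$ is a bijective isometry of $D$. Pairing with the basis shows that $z'=\Lambda z$ for every pair $(z,z')$ of depth $96$. Applied to $(z_iz_j,z'_iz'_j)$, this shows that $\Lambda$ is an algebra automorphism. Applied to $(\theta,\theta)$, it shows that $\Lambda$ fixes $E$ pointwise. By Skolem--Noether, $\Lambda=\Ad\tau$ for some $\tau\in T(F)$. Finally, applied to $(\delta_W^{-1}z_i\delta_W,\delta_W'^{-1}z'_i\delta'_W)$, it gives
\begin{equation}\label{eq:exact}
\delta'_W=\tau\delta_W\tau^{-1}\qquad(W\in\calW).
\end{equation}
Put $s=\tau^{-1}t$. By hypothesis $s\notin\frakM$, which leaves two cases.

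\medskip\noindent
\emph{Step 3: the case $s_\frakp\notin T_\frakp^1$.}
If $j(W^*,s_\frakp W^*)<m/2$ for all $W\in\calW$, then $\mu\ll p^{-mn/10}$ by Lemma \ref{lem:grass}, and we are done. So suppose some $W\in\calW$ has $j=j(W^*,s_\frakp W^*)\ge m/2$.

Let $\beta=\gamma_0^{-1}\tau^{-1}\gamma'_0$. By \eqref{eq:exact}, $\gamma'_W=\tau\gamma_W\beta$ for all $W\in\calW$. By \eqref{eq:vertex}, $\gamma_W^{-1}$ therefore carries the pair $([L_{W^*}],[L_{s_\frakp W^*}])$ to the fixed pair $(o,\beta o)$. Thus every $\gamma_W^{-1}o$ precedes both $o$ and $\beta o$. By Lemma \ref{lem:pred}, there are $O(p^{-j(n-j)}|\Gr_m|)$ such classes.

If $\gamma_W^{-1}o=\gamma_{W'}^{-1}o$, then $\gamma_W\gamma_{W'}^{-1}$ lies in the finite set $G(F)\cap\Omega^4$. Since $\gamma_W$ determines $W$, we conclude that
\[ \mu\ll p^{-j(n-j)}\le p^{-3mn/8}\le Y^{-1}. \]

\medskip\noindent
\emph{Step 4: the case $d(s)>Y$.}
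Put
\[ B=\Omega^8\cap s\Omega^8s^{-1},\qquad B'=\Omega^{16}\cap s\Omega^{16}s^{-1}. \]
Both have component $K_\frakp$ at $\frakp$. By \eqref{eq:exact}, $s^{-1}\delta_Ws=t^{-1}\delta'_Wt$. So $\delta_W^\frakp\in B$ for $W\in\calW$. With $a=(\gamma_0^{-1})^\frakp$, it follows that $\gamma_W^{-1}g_{W^*}\in aB$.

Let $u$ and $u'$ be the characteristic functions of the images of $B$ and $aB'$ in $X$. For $b\in B$ and $W\in\calW$, we have just seen that $u'(g_{W^*}b^\frakp)=1$. Hence $A_{\frakp,m}u'\ge\mu u$. The function $u$ is right invariant under $T_v\cap K_v$ for $v\notin S$, so it is orthogonal to all characters outside the finite group $\calX_S$. By \eqref{eq:gap},
\[ \mu\|u\|_1\le\langle A_{\frakp,m}u',u\rangle\ll\|u\|_1\|u'\|_1+p^{-mn/10}\|u\|_1^{1/2}\|u'\|_1^{1/2}. \]
The map $\Omega^8\to X$ has fibers of bounded size, so $\|u\|_1\gg\vol(B)$. By \eqref{eq:gvol}, $\|u'\|_1\ll\vol(B)\ll d(s)^{-1}$. Thus
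\[ \mu\ll d(s)^{-1}+p^{-mn/10}\ll Y^{-1}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minor}]
Translating by $T(F)$, we may assume that $x$ and $y=xt$ lie in $\Omega$. The quantity to be bounded is
\[ \Av_{W\in\Gr_m(\F_p)}\calK(xg_W,yg_W)=\Av_W\calK(\xi_W,\xi'_W). \]
By Proposition \ref{prop:few}, the terms with $h_W\notin H$ are $O(\eta)$. The other terms are $O(1)$, and by Proposition \ref{prop:closing} they have density $O(|H|/Y)$. This is $O(\eta)$ by \eqref{eq:p2}.
\end{proof}

\section{Global toric periods}

We keep the notation and assumptions of the previous section.

\subsection{The mean square formula}

Let $\calX_T\subset\calX_S$ be the group of characters in $\calX$ that are trivial on $T(\A)$. By class field theory, these cut out the maximal abelian subextension of $E/F$. So by \eqref{H}, $\calX_T$ is trivial unless $E/F$ is cyclic, in which case $n$ is prime and $|\calX_T|=n$. For $\omega\in\calX_T$, put
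\[ \alpha(\phi,\omega\phi)=\int_{T(\A)}\langle\pi(t)\phi,\omega\phi\rangle\overline{\chi(t)}\,dt. \]
We may replace $\omega\phi$ here by its projection to $\pi$. The integral then converges absolutely, by \eqref{eq:decay} and Lemmas \ref{lem:unr}(i) and \ref{lem:large}. The value $\omega(g_\bW)$ does not depend on $\bW$, and we denote it by $\omega_Z$.

The following statement contains Theorem \ref{thm:mean}.

\begin{thm}\label{thm:mean2}
As $Z\to\infty$,
\[ N_Z\Av_\bW|P_\chi(\pi(g_\bW)\phi)|^2=\sum_{\omega\in\calX_T}\omega_Z\,\alpha(\phi,\omega\phi)+o(1). \]
\end{thm}

\begin{proof}
The average on the left is $\int_{[T]}\Phi(t)\overline{\chi(t)}\,dt$, where
\[ \Phi(t)=\int_{[T]}\Av_\bW\phi(xtg_\bW)\overline{\phi(xg_\bW)}\,dx. \]
Off the image of $\frakM$, Theorem \ref{thm:minor} gives $\Phi(t)\ll\eta$.

We first show that $\frakM$ injects into $[T]$. Otherwise some $\tau\ne1$ in $T(F)$ has $\tau_\frakp\in T_\frakp^1$ and $d(\tau)\le Y^2$. By \eqref{H}, its eigenvalues are distinct, so
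\[ \Delta=\prod_{i\ne j}(1-\tau_i/\tau_j) \]
lies in $F^\times$. We have $|\Delta|_v\le d(\tau_v)$ at the finite places, $|\Delta|_v\ll d(\tau_v)$ at the infinite places, and $|\Delta|_\frakp\le p^{-n(n-1)}$. The product formula gives $p^{n(n-1)}\ll Y^2$, which is false for large $Z$.

Now let $s\in\frakM$. Then $s_\frakp$ fixes every $W_\frakp$. For $g=g_{W_\frakq}g_{W_\frakr}$, put $u_g(x)=\phi(xs^\frakp g)\overline{\phi(xg)}$, so that
\[ \Phi(s)=\Av_g\int_{[T]}A_{\frakp,m}u_g(x)\,dx. \]
We apply Lemma \ref{lem:equi}. At $\frakq$ and $\frakr$, its set $B$ is the common stabilizer of two subspaces. Together with \eqref{eq:gvol}, this gives $\vol(B)^{-1/2}\ll Yq^{kn}r^{mn}$. So the error term is $O(\eta)$ by \eqref{eq:p3}. The integral over $[T]$ removes the characters outside $\calX_T$. For $\omega\in\calX_T$,
\[ \langle u_g,\omega\rangle=\omega(g)\langle\pi(g^{-1}s^\frakp g)\phi,\omega\phi\rangle. \]
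Both $\phi$ and $\omega\phi$ are fixed by $K^S$, and we obtain
\[ \Phi(s)=b_\frakq(s_\frakq)\,b_\frakr(s_\frakr)\sum_{\omega\in\calX_T}\omega_Z\langle\pi(s)\phi,\omega\phi\rangle+O(\eta). \]
Here $b_\frakq(h)=\Av_{W_\frakq}\varphi_\frakq(g_{W_\frakq}^{-1}hg_{W_\frakq})$, and $b_\frakr$ is defined in the same way.

The function $b_\frakq$ equals $1$ on $T_\frakq^1$. On the rest of $T_\frakq$ it is $O(q^{-kn/10})$, by Lemma \ref{lem:grass} with $\rho=n$. Hence
\[ [T_\frakq:T_\frakq^1]\int_{T_\frakq}b_\frakq=1+O(q^{n-kn/10})=1+o(1), \]
and likewise at $\frakr$. The functions $\chi(s)$, $d(s)$ and $\langle\pi(s)\phi,\omega\phi\rangle$ are invariant under $T_\frakp T_\frakq T_\frakr$. Therefore
\[ N_Z\int_{[T]}\Phi\bar\chi=(1+o(1))\sum_{\omega\in\calX_T}\omega_Z\int_{d(s)\le Y}\langle\pi(s)\phi,\omega\phi\rangle\overline{\chi(s)}\,ds+O(N_Z\eta), \]
where $s$ runs over $T(\A)$. Since $Y\to\infty$ and $N_Z\eta\le(pqr)^n\eta\to0$, the theorem follows.
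\end{proof}

\subsection{The local--global principle}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $P_\chi\ne0$ on $\pi$, then each $\pi_v$ has a nonzero $(T_v,\chi_v)$-equivariant functional. When $T_v$ is compact, this means that $\chi_v$ occurs in $\pi_v$.

Conversely, assume the local conditions. Then $\alpha_v\ne0$ at every place, by Proposition \ref{prop:local} and Lemma \ref{lem:large}. Choose $\phi_v$ with $\alpha_v(\phi_v,\phi_v)\ne0$. By Lemma \ref{lem:unr}(i), for almost all $v$ we may take the spherical unit vector, and then
\[ \alpha_v(\phi_v,\phi_v)=1+O(q_v^{-n/10}). \]
At infinity, continuity lets us take $\phi_v$ finite under a maximal compact subgroup. Then $\phi=\otimes\phi_v$ is an automorphic form with $\alpha(\phi,\phi)\ne0$. If $E/F$ is not cyclic, Theorem \ref{thm:mean2} now shows that $P_\chi\ne0$ on $\pi$.

Suppose $E/F$ is cyclic and $P_\chi=0$ on $\pi$. Let $\omega$ generate $\calX_T$. Then
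\[ \omega_Z=\omega(\frakp)^{-m}\omega(\frakq)^{-k}\omega(\frakr)^{-m}. \]
By Chebotarev, we may prescribe $\omega(\frakp)$, $\omega(\frakq)$ and $\omega(\frakr)$ to be any primitive $n$-th roots of unity. As $n$ is prime, we can thus make $\omega_Z$ equal any given $n$-th root of unity $\zeta$ for all large $Z$. Theorem \ref{thm:mean2} gives $\sum_i\zeta^i\alpha(\phi,\omega^i\phi)=0$. Summing over $\zeta$ gives $\alpha(\phi,\phi)=0$, a contradiction.
\end{proof}

\subsection{The toric basis problem}

\begin{proof}[Proof of Corollary \ref{cor:basis}]
Let $V$ be the set of $u\in L^2_0(X)$ such that $P_1(R(\kappa)u)=0$ for all $\kappa\in C_c^\infty(G(\A))$. This is a closed $G(\A)$-invariant subspace. If a nonzero form in $S(\calO)$ has zero integral over every packet, then it lies in $V$. So $V$ contains an irreducible $\pi$ with a nonzero $\hat\calO^\times$-fixed vector. By \eqref{eq:repro}, $P_1$ vanishes on the automorphic forms in $\pi$.

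Let $v$ be a place where $E_v$ is a field. If $\calO_v\simeq M_n(\frako_v)$, then $\pi_v$ is large, and it has a $T_v$-fixed vector by Lemma \ref{lem:unr}(ii). Otherwise $E_v/F_v$ is unramified, so $T_v$ is the image of $\frako_{E_v}^\times$. By Skolem--Noether, a conjugate of this group lies in $\calO_v^\times$, and again $\pi_v$ has a $T_v$-fixed vector. This contradicts Theorem \ref{thm:main}.
\end{proof}

\begin{rem}
Suppose $\calO$ is special of unramified type, in the following sense: at each finite place where $D$ ramifies, $\calO_v$ contains the integers of an unramified extension of degree $n$. No condition is needed elsewhere. Every maximal order has this property.

By weak approximation, there are infinitely many $S_n$-fields $E$ which are inert at those places, split at the other finite places where $\calO$ is not maximal, and complex above the real places where $D$ ramifies. Each of them embeds in $D$, and $\calO$ is adapted to it. So the toric basis problem has a positive answer for all such orders in degree $n\ge n_0$.
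\end{rem}

\begin{thebibliography}{ELMV}

\bibitem[AP]{AP} U. K. Anandavardhanan and D. Prasad, \emph{A local-global question in automorphic forms}, Compos. Math. \textbf{149} (2013).

\bibitem[BR]{BR} A. I. Badulescu and D. Renard, \emph{Unitary dual of $\GL(n)$ at archimedean places and global Jacquet--Langlands correspondence}, Compos. Math. \textbf{146} (2010).

\bibitem[BSP]{BSP} S. B\"ocherer and R. Schulze-Pillot, \emph{On a theorem of Waldspurger and on Eisenstein series of Klingen type}, Math. Ann. \textbf{288} (1990).

\bibitem[BFG+]{BFG} N. Borade, J. Franzel, J. Girsch, W. Yao, Q. Yu and E. Zelingher, \emph{On tori periods of Weil representations of unitary groups}, arXiv:2402.16808.

\bibitem[COU]{COU} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. \textbf{144} (2001).

\bibitem[CL]{CL} G. Cornelissen and O. Lorscheid, \emph{Toroidal automorphic forms, Waldspurger periods and double Dirichlet series}, arXiv:0906.5284.

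\bibitem[Cor]{Cor} C. Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. \textbf{148} (2002).

\bibitem[Cow]{Cow} M. Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. \textbf{739}, Springer, 1979.

\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).

\bibitem[Eic]{Eic} M. Eichler, \emph{The basis problem for modular forms and the traces of the Hecke operators}, Lecture Notes in Math. \textbf{320}, Springer, 1973.

\bibitem[ELMV]{ELMV} M. Einsiedler, E. Lindenstrauss, P. Michel and A. Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. \textbf{173} (2011).

\bibitem[EMV]{EMV} M. Einsiedler, G. Margulis and A. Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. \textbf{177} (2009).

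\bibitem[Gro]{Gro} B. H. Gross, \emph{Heights and the special values of $L$-series}, CMS Conf. Proc. \textbf{7}, Amer. Math. Soc., 1987.

\bibitem[HC]{HC} Harish-Chandra, \emph{Discrete series for semisimple Lie groups. II}, Acta Math. \textbf{116} (1966).

\bibitem[HPS]{HPS} H. Hijikata, A. Pizer and T. Shemanske, \emph{The basis problem for modular forms on $\Gamma_0(N)$}, Mem. Amer. Math. Soc. \textbf{82} (1989).

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations. I}, Amer. J. Math. \textbf{103} (1981).

\bibitem[LMW]{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, arXiv:2211.11099.

\bibitem[LRS]{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{The variance of arithmetic measures associated to closed geodesics on the modular surface}, J. Mod. Dyn. \textbf{3} (2009).

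\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford Univ. Press, 1995.

\bibitem[Mar]{Mar} K. Martin, \emph{The basis problem revisited}, Trans. Amer. Math. Soc. \textbf{373} (2020).

\bibitem[MV]{MV} P. Michel and A. Venkatesh, \emph{Equidistribution, $L$-functions and ergodic theory: on some problems of Yu.~Linnik}, Proc. Int. Congr. Math., Madrid, 2006.

\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989).

\bibitem[Ols]{Ols} J. E. Olson, \emph{Sums of sets of group elements}, Acta Arith. \textbf{28} (1975).

\bibitem[Sai]{Sai} H. Saito, \emph{On Tunnell's formula for characters of $\GL(2)$}, Compositio Math. \textbf{85} (1993).

\bibitem[SW]{SW} M. Suzuki and S. Wakatsuki, \emph{Zeta functions and nonvanishing theorems for toric periods on $\GL_2$}, arXiv:2005.02017.

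\bibitem[Tun]{Tun} J. Tunnell, \emph{Local $\epsilon$-factors and characters of $\GL(2)$}, Amer. J. Math. \textbf{105} (1983).

\bibitem[Vat]{Vat} V. Vatsal, \emph{Uniform distribution of Heegner points}, Invent. Math. \textbf{148} (2002).

\bibitem[Ven]{Ven} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172} (2010).

\bibitem[Wal]{Wal} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985).

\bibitem[Zag]{Zag} D. Zagier, \emph{Eisenstein series and the Riemann zeta function}, Automorphic forms, representation theory and arithmetic (Bombay, 1979), Tata Inst. Fund. Res., 1981.

\end{thebibliography}

\end{document}
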